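# Exponential conjugator length and hard decision problems in a lattice in a product of trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group acting freely and vertex-transitively on a product of two trees, hence CAT(0) and biautomatic, whose conjugator length function is exponential and whose conjugacy problem is PSPACE-complete. The classical upper bounds for conjugacy in non-positively curved groups are therefore sharp. The word problem of the same group is P-complete, which answers a question on automatic groups left open by Lohrey in 2005. Its compressed word problem is EXPTIME-complete, its compressed conjugacy problem is EXPSPACE-complete, and solvability of systems of equations in it is undecidable. The method uses square tilings, and shares with the comb construction of Ganardi, Hucke, Lohrey and Noeth the idea of letting two independently compressible words interact.

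## 1. Introduction

The *conjugator length function* $\mathrm{CL}(n)$ of a finitely generated group is the least number such that any two conjugate words of total length at most $n$ have a conjugator of length at most $\mathrm{CL}(n)$. A *straight-line program* (SLP) is a context-free grammar generating a single word. In the *compressed* word and conjugacy problems, the input words are given by SLPs.

### Previous results

**Conjugacy.** CAT(0) groups and biautomatic groups satisfy $\mathrm{CL}(n)\le 2^{O(n)}$ ([GS], [BH, Chapter III.Γ]). This is the basis of the classical solution of their conjugacy problem. Whether the bound is sharp has been an open question; see [Sa] and the recent survey [BRS] for background. Conjugator length is linear in hyperbolic groups, right-angled Artin groups and mapping class groups. In the first two classes, conjugacy is decidable in linear time [EH, CGW]. Many fast-growing conjugator length functions occur among general finitely presented groups [BRS, GW]. To my knowledge, however, no CAT(0) or biautomatic group was known to have superpolynomial conjugator length or an NP-hard conjugacy problem.

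**The word problem.** Automatic groups have a quadratic-time word problem [E+]. Lohrey [Lo05] constructed an automatic *monoid* with a P-complete word problem and left the case of groups open.

**The compressed word problem.** This problem is P-complete for non-abelian free groups. It is in P for virtually special groups [Lo14] and for hyperbolic groups [HLS]. It is PSPACE-complete for Thompson's groups, the Grigorchuk group and certain wreath products [BFLW], and EXPSPACE-complete for a certain self-similar group [WW]. None of these hard examples is known to be automatic or CAT(0).

**Equations.** Solvability of systems of equations is decidable in hyperbolic groups [DG] and in right-angled Artin groups [DM]. I know of no earlier CAT(0) or biautomatic group in which it is undecidable.

### New results

**Theorem.** There is a group $\Gamma$ that acts freely on a product of two regular trees of finite degree, transitively on the vertices, and has the following properties.

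1. $\mathrm{CL}(n)=2^{\Theta(n)}$.
2. The conjugacy problem is PSPACE-complete, and the compressed conjugacy problem is EXPSPACE-complete.
3. The word problem is P-complete, and the compressed word problem is EXPTIME-complete.
4. It is undecidable whether a finite system of equations with constants has a solution in $\Gamma$.

P-completeness refers to logspace reductions. The other completeness statements refer to polynomial-time reductions.

The group $\Gamma$ is the fundamental group of a compact non-positively curved square complex, so it is CAT(0) and biautomatic. The upper bounds in 1–3 hold in every biautomatic group, so these statements are optimal. By the time hierarchy theorem, the compressed word problem of $\Gamma$ is unconditionally not in P. Yet $\Gamma$ has the same unlabelled Cayley graph as a direct product of two free groups. Statement 1 already holds for an explicit group with 35 generators and 150 relations of length four (Section 5).

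### The idea

Ganardi, Hucke, Lohrey and Noeth [GHLN] exploit the following fact. The preorder traversal of a comb-shaped tree is essentially a *concatenation* of two words, which can be compressed independently. The tree itself *pairs the two words letter by letter*. A fixed finite automaton running on the tree can therefore solve a hard problem about the paired words (one taken from [Lo11]).

For the compressed word problem we likewise use two independently compressible words, which span a tiled rectangle. The obstacle is that non-positive curvature requires any two adjacent sides of a tile to determine the tile. This forbids the obvious way to pair row $i$ with column $i$, namely a diagonal signal on a blank background.

We obtain the pairing instead from one linear tile rule over $\mathbb F_3$. After a change of basis, a square of side $3^j$ behaves exactly like a comb (equation (4)). The rule gives a circular memory, which we use for conjugacy. It also gives a way to address individual columns, which we use for the word problem.

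Linear tile rules are known from automata generating lamplighter groups [BDR], and Caprace and Vast [CV] showed that they produce self-similar tilings. Tile sets that are deterministic from all four corners were used for aperiodicity and undecidability in [KP, Lu]. Our proofs do not depend on those results.

## 2. Complete tile systems

Let $A$ and $B$ be disjoint finite sets of *horizontal* and *vertical* letters. A *tile system* consists of one relation
$$ba=a'b'\qquad(a'\in A,\ b'\in B)$$
for each $(b,a)\in B\times A$. It is *complete* if

- $(b,a)\mapsto(a',b')$ is a bijection,
- $a\mapsto a'$ is a bijection for each fixed $b$, and
- $b\mapsto b'$ is a bijection for each fixed $a$.

Let $\Gamma$ be the group with generators $A\cup B$ and these relations. Completeness says that the vertex link of the presentation complex is the complete bipartite graph on $A^{\pm1}$ and $B^{\pm1}$. We use the following standard facts.

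**Fact 1** ([Wi, BM, GM]). The universal cover of this complex is the product of regular trees of degrees $2|A|$ and $2|B|$. The subgroups $H=\langle A\rangle$ and $V=\langle B\rangle$ are free on $A$ and $B$. Every $\gamma\in\Gamma$ is uniquely a product $hv$ with $h\in H$ and $v\in V$, and $|\gamma|=|h|+|v|$.

**Fact 2** ([NR]). A group acting properly and cocompactly on a CAT(0) cube complex is biautomatic. In particular, $\Gamma$ is biautomatic.

A relation $ba=a'b'$ can also be written as
$$b^{-1}a'=ab'^{-1},\qquad b'a^{-1}=a'^{-1}b,\qquad b'^{-1}a'^{-1}=a^{-1}b^{-1}.$$
By completeness, any word $v$ over $B^{\pm1}$ can therefore be *pushed through* any word $u$ over $A^{\pm1}$, starting with the rightmost letter of $v$. The result is an equation $vu=u'v'$ in which lengths and sign patterns are preserved.

If $B\times A$ is partitioned into rectangles $B'\times A'$, each carrying a complete system, then the union of these systems is complete. We use two kinds of rectangle.

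- **Controlled rectangles.** Here $a'=\pi(a)$ for a fixed permutation $\pi$, and $b'=\sigma_a(b)$ for permutations $\sigma_a$. The roles of $A'$ and $B'$ may also be exchanged. Such systems are clearly complete.
- **Linear rectangles.** Here $A'=\{x_a:a\in\mathbb F_3\}$, $B'=\{t_s:s\in\mathbb F_3\}$, and
$$t_s\,x_a=x_{a-s}\,t_{s+a}.\tag{1}$$
This system is complete because $\begin{pmatrix}1&-1\\1&1\end{pmatrix}$ is invertible over $\mathbb F_3$ and has nonzero diagonal entries.

### The upper bounds

We recall why the upper bounds in the Theorem hold in every biautomatic group. The word problem is in P [E+].

Suppose $u\gamma=\gamma u'$, and let $\gamma_j$ be the prefixes of the normal form of $\gamma$. The two-sided fellow-traveller property gives
$$|\gamma_j^{-1}u\gamma_j|=O(|u|+|u'|).$$
So $u$ and $u'$ are joined by a chain of elements of linear length in which consecutive elements are conjugate by a generator. Deleting repetitions gives $\mathrm{CL}(n)\le2^{O(n)}$. Guessing the chain one element at a time puts conjugacy in nondeterministic polynomial space, which equals PSPACE.

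Decompressing the input gives the EXPTIME and EXPSPACE bounds. It remains to prove the lower bounds and statement 4.

## 3. The comb lemma

This section uses only relation (1). Identify a word $x_{f_0}\cdots x_{f_{N-1}}$ with the polynomial $f=\sum_j f_jz^j$ of degree less than $N$, regarded as an element of $R_N=\mathbb F_3[z]/(z^N)$. Put
$$w=\frac{1+z}{1-z},\qquad \lambda(f)=\sum_{j<N}f_j.$$
Pushing $t_s$ through this word replaces $f_j$ by $f_j-s-\sum_{i<j}f_i$. Since $1-z/(1-z)=w$ in characteristic 3, the effect is
$$f\longmapsto wf-\frac{s}{1-z},\qquad s\longmapsto s+\lambda(f).\tag{2}$$

Now let $N$ be a power of 3, and define
$$E_i=(1-z)^i(1+z)^{N-1-i}\qquad(0\le i<N).$$
For $\mathbf a=a_0\cdots a_{N-1}\in\mathbb F_3^N$, let $[\mathbf a]$ be the word of length $N$ corresponding to $\sum_i a_iE_i$. It can be computed from $\mathbf a$ in polynomial time.

**Lemma 1.** Let $N$ be a power of 3.

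(a) We have $E_{N-1}=1+z+\dots+z^{N-1}$, and $wE_i=E_{i-1}$ in $R_N$, with indices modulo $N$.

(b) The map $\mathbf a\mapsto[\mathbf a]$ is a bijection onto $\{x_0,x_1,x_2\}^N$, and
$$t_s\,[a_0a_1\cdots a_{N-1}]=[a_1\cdots a_{N-1}\,(a_0-s)]\;t_{s+a_0}.\tag{3}$$

(c) If $n\le N$ is a power of 3 and $\mathbf a\in\mathbb F_3^n$, then $[0^{N-n}\mathbf a]=[\mathbf a]^{N/n}$.

(d) For $0\le i,j<N$, the coefficient of $z^j$ in $E_i$ is zero if and only if $i$ and $j$ both have the ternary digit 1 in some common position.

*Proof.* We use the identities $(1\pm z)^N=1\pm z^N$.

(a) We have $E_{N-1}=(1-z^N)/(1-z)$. The identity $wE_i=E_{i-1}$ is immediate for $i\ge1$. In $R_N$ we also have $wE_0=(1+z)^N/(1-z)=1/(1-z)=E_{N-1}$.

(b) Since $\deg E_i<N$, we have $\lambda(E_i)=E_i(1)$. This is $0$ for $i\ge1$, and it is $2^{N-1}=1$ for $i=0$. By (a), $\lambda(w^jE_i)=\delta_{ij}$ for $0\le i,j<N$. So the $E_i$ form a basis of $R_N$. Equation (3) now follows from (2), from (a), and from $1/(1-z)=E_{N-1}$.

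(c) The polynomial $E_{N-n+i}$ for length $N$ is the polynomial $E_i$ for length $n$ multiplied by
$$(1-z)^{N-n}=\frac{1-z^N}{1-z^n}=1+z^n+\dots+z^{N-n}.$$

(d) Let $i_0,i_1,\dots$ be the $\log_3N$ ternary digits of $i$. Then $E_i=\prod_k \phi_{i_k}(z^{3^k})$, where
$$\phi_0=1+2z+z^2,\qquad \phi_1=1-z^2,\qquad \phi_2=1+z+z^2.$$
The coefficient of $z^j$ in $E_i$ is the product, over $k$, of the coefficients of $z^{j_k}$ in $\phi_{i_k}$. Of the nine coefficients of $\phi_0,\phi_1,\phi_2$, only that of $z$ in $\phi_1$ vanishes. ∎

Applying (3) $N$ times gives
$$t_{s_{N-1}}\cdots t_{s_0}\,[a_0\cdots a_{N-1}]
=[(a_0-s_0)\cdots(a_{N-1}-s_{N-1})]\;t_{s_{N-1}+a_{N-1}}\cdots t_{s_0+a_0}.\tag{4}$$
Thus $s_i$ interacts with $a_i$ and with nothing else. This is the nested pairing found in the traversal of a comb.

## 4. The group

### A Turing machine

Fix five languages:

- $L_1$, which is P-complete;
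- $L_2$, which is EXPTIME-complete;
- $L_3$, which is PSPACE-complete;
- $L_4$, which is EXPSPACE-complete;
- $L_5$, which is recursively enumerable and undecidable.

Fix a deterministic one-tape Turing machine $\mathcal M$ that never moves left of its starting cell and does not start in a halting state. The first letter $i\in\{1,\dots,5\}$ of an input is called its *type*. On inputs of type $i$, the machine accepts exactly when the rest of the input is in $L_i$. For $i\le4$ it obeys the corresponding time or space bound.

Describe $\mathcal M$ in the usual way by a local rule $\Phi:\Sigma^3\to\Sigma$. The alphabet $\Sigma$ consists of the tape symbols and the pairs (state, tape symbol). A pair containing the accepting state is an *accepting symbol*.

We let the head disappear one step after halting. The space-time diagram then contains exactly one accepting symbol if $\mathcal M$ accepts, and none otherwise. Identify $\Sigma$ with a cyclic group so that the blank is $0$. Then $\Phi(0,0,0)=0$.

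Let $c(y)\in\Sigma^+$ be the initial configuration on input $y$. Configurations are finite words, extended by one letter whenever the head enters a new cell.

### A queue machine

A *queue machine* consists of a finite state set $Q$ and a partial map $Q\times\mathbb F_3\to Q\times\mathbb F_3$. Write its transitions as $\tau=(p,\xi,p',\xi')$. Such a transition acts on configurations by
$$(p,\ \xi\,a_1\cdots a_{N-1})\to(p',\ a_1\cdots a_{N-1}\,\xi').$$
The queue length $N$ never changes.

Fix an injective block code $\kappa:\Sigma\to\{1,2\}^\beta$ and put $\hat y=\kappa(c(y))$.

**Lemma 2.** There is a queue machine with states $q_0$ and $q_f$, and no transition from $q_f$, with the following property. For $N\ge|\hat y|$, we have
$$(q_0,0^{N-|\hat y|}\hat y)\to^*(q_f,0^N)$$
if and only if $\mathcal M$ accepts $y$ using only configurations $c$ with $|\kappa(c)|\le N$.

*Proof.* The machine works in sweeps. A sweep starts in state $q_0$ with queue $0^{N-|\kappa(c)|}\kappa(c)$, and first copies the leading zeros to the back.

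From the first nonzero symbol on, the machine writes $0^{2\beta}\kappa(c')$, where $c'$ is the successor of $c$. Finite memory suffices, because each letter of $c'$ depends on three consecutive letters of $c$ and the output is delayed by two blocks.

The stream read during this phase is a prefix of
$$\kappa(c)\;0^{N-|\kappa(c)|+2\beta}\;\kappa(c').$$
So the first zero marks the end of $c$. If the machine meets another nonzero symbol before it has finished writing, it halts without entering $q_f$. This happens exactly when $|\kappa(c')|>N$. Otherwise the sweep ends with queue $0^{N-|\kappa(c')|}\kappa(c')$.

If $c'$ has no accepting symbol, the next sweep begins. If it has one, the machine copies the leading zeros, replaces the nonzero symbols by zeros, copies one more zero, and enters $q_f$. ∎

Add to this machine two new states $q_+,q_-$ and the five transitions
$$(q_+,1,q_+,0),\quad(q_+,0,q_-,1),\quad(q_-,0,q_-,0),\quad(q_-,1,q_-,1),\quad(q_-,2,q_+,2).\tag{5}$$
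They implement a binary counter with end marker 2. From now on, $Q$ and $\tau$ refer to the enlarged machine.

### The presentation

The horizontal letters are:

- $x_0,x_1,x_2$ and the states $q\in Q$;
- the *cells* $(\alpha,d,\rho)\in\{0,1\}\times\Sigma\times\mathbb F_3^4$;
- three letters $e,h_1,h_2$.

In a cell, $d$ is called the *datum*. The cell is *active* if $\alpha=1$. It has *role $i$* if it is active and $\rho_i$ is the only nonzero coordinate of $\rho$.

The vertical letters are as follows, where $s\in\mathbb F_3$:

- $t(\tau,s,\varepsilon)$, for each transition $\tau$ and each $\varepsilon\in\mathbb Z/2$;
- $k_i(s)$, for $1\le i\le4$;
- $g(\sigma)$, for $\sigma\in\Sigma^3$;
- $r(s)$, and two letters $v_1,v_2$.

The relations are as follows.

**(R1)** $t(\tau,s,\varepsilon)\,x_a=x_{a-s}\,t(\tau,s+a,\varepsilon)$.

**(R2)** For $\tau=(p,\xi,p',\xi')$ and $q\in Q$,
$$t(\tau,s,\varepsilon)\,q=\pi_\tau(q)\,t(\tau,s-\xi,\varepsilon+\chi).$$
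Here $\pi_\tau$ exchanges $p$ and $p'$ and fixes all other states. We set $\chi=0$ if $q=p$ and $s=2\xi-\xi'$, and $\chi=1$ otherwise.

**(R3)** $k_i(s)\,(\alpha,d,\rho)=(\alpha,d,\rho')\,k_i(s+\rho_i)$, where $\rho'$ is $\rho$ with $\rho_i$ replaced by $\rho_i-s$.

**(R4)** If $(\alpha,d,\rho)$ has role $i\le3$, then
$$g(\sigma)\,(\alpha,d,\rho)=(\alpha,d,\rho)\,g(\sigma'),$$
where $\sigma'$ is $\sigma$ with $\sigma_i$ replaced by $\sigma_i+d$. If the cell has role 4, then
$$g(\sigma)\,(\alpha,d,\rho)=(\alpha,d+\Phi(\sigma),\rho)\,g(\sigma).$$

**(R5)** If $d$ is an accepting symbol, then $r(s)\,(\alpha,d,\rho)=(\alpha,d,\rho)\,r(s+1)$.

**(R6)** $r(s)\,e=e\,r(-s)$.

**(R7)** Every other pair $(b,a)\in B\times A$ commutes.

Relations (R1) and (R3) split into linear rectangles. All the others split into controlled rectangles. Hence the system is complete. Let $\Gamma$ be its group.

## 5. Conjugacy

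Fix a power $N$ of 3. To a configuration $K=(q,\mathbf a)$ with queue length $N$, associate the word
$$W(K)=[\mathbf a]\,q.$$
By Lemma 1(b), this is a bijection from such configurations onto $\{x_0,x_1,x_2\}^NQ$. Pushing a letter of $B^{\pm1}$ through a word of this form yields another word of this form.

Let $\mathcal G_N$ be the undirected graph on these configurations whose edges are the steps of the queue machine.

**Lemma 3.** The words $W(K)$ and $W(K')$ are conjugate in $\Gamma$ if and only if $K$ and $K'$ are connected in $\mathcal G_N$. In that case, the length of a shortest conjugator equals their distance in $\mathcal G_N$.

*Proof.* First consider conjugation by a letter $b\in B$. Push $b$ through $W(K)$ to obtain $bW(K)=W(K_1)b'$. We determine when $b'=b$.

If $b$ is not a $t$-letter, then $b'=b$ and $K_1=K$ by (R7).

Now let $b=t(\tau,s,\varepsilon)$ with $\tau=(p,\xi,p',\xi')$, and let $K=(q,a_0\cdots a_{N-1})$. By (3) and (R2),
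$$K_1=\bigl(\pi_\tau(q),\ a_1\cdots a_{N-1}(a_0-s)\bigr),\qquad b'=t(\tau,\ s+a_0-\xi,\ \varepsilon+\chi),$$
where $\chi=0$ exactly when $q=p$ and $s+a_0=2\xi-\xi'$. Hence $b'=b$ if and only if
$$q=p,\qquad a_0=\xi,\qquad s=\xi-\xi'.$$
In this case $K\to K_1$ by the transition $\tau$.

Every machine step arises in this way. So a path of length $n$ in $\mathcal G_N$ gives a conjugator of length at most $n$.

Conversely, suppose $\gamma W(K)\gamma^{-1}=W(K')$. Write $\gamma=hv$ as in Fact 1, where $v=b_n^{\eta_n}\cdots b_1^{\eta_1}$ is reduced and $\eta_j=\pm1$. Push the letters of $v$ through $W(K)$ one at a time:
$$b_j^{\eta_j}\,W(K_{j-1})=W(K_j)\,(b'_j)^{\eta_j},\qquad K_0=K.$$
With $v'=(b'_n)^{\eta_n}\cdots(b'_1)^{\eta_1}$, this gives
$$W(K_n)\,v'=v\,W(K)=\bigl(h^{-1}W(K')h\bigr)\,v.$$
By the uniqueness in Fact 1, $v'=v$ in $V$ and $W(K_n)=h^{-1}W(K')h$ in $H$.

The word $v'$ has length $n$ and equals the reduced word $v$ of length $n$ in a free group. So $b'_j=b_j$ for every $j$. By the first part of the proof, $K_{j-1}$ and $K_j$ are equal or adjacent in $\mathcal G_N$. For $\eta_j=-1$, apply that part to $b_jW(K_j)=W(K_{j-1})b_j$.

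The positive words $W(K_n)$ and $W(K')$ are conjugate in the free group $H$, so they are cyclic shifts of each other. Each has exactly one letter from $Q$, namely its last letter. Hence $K_n=K'$. The distance from $K$ to $K'$ is therefore at most $n\le|\gamma|$. ∎

We now use a standard observation about deterministic machines (cf. [LP]). Suppose $K'$ has no successor. For any step $K_1\to K_2$, the run from $K_1$ reaches $K'$ if and only if the run from $K_2$ does, and the former is then one step longer. Together with Lemma 3 this gives the following.

**Corollary 4.** If $K'$ has no successor, then $W(K)$ and $W(K')$ are conjugate if and only if $K\to^*K'$. In that case, the length of a shortest conjugator is the length of this run.

**Proof of statement 1.** Let $N\ge3$ be a power of 3, and start the counter (5) in $(q_+,0^{N-1}2)$.

As long as the first $N-1$ symbols are not all 1, a round of $N$ steps increments the binary number they represent (least significant bit first) and returns to state $q_+$. After $2^{N-1}-1$ rounds, the configuration is $(q_+,1^{N-1}2)$. After $N-1$ further steps it is $(q_+,2\,0^{N-1})$, which has no successor.

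So the two words
$$[0^{N-1}2]\,q_+\qquad\text{and}\qquad[2\,0^{N-1}]\,q_+,$$
each of length $N+1$, are conjugate. Their shortest conjugator has length exactly
$$N2^{N-1}-1\ \ge\ 2^N.$$
Given $n\ge8$, choose the largest power $N$ of 3 with $2N+2\le n$. Then $N>(n-2)/6$, so
$$\mathrm{CL}(n)\ge2^{(n-2)/6}.\qquad∎$$

The same proof applies to the group defined by (R1) and (R2) for the counter (5) alone. That group has 5 horizontal generators, 30 vertical generators and 150 relations.

**Proof of statement 2.** Let $y$ be an input of type 3 or 4. Let $n$ be the least power of 3 with $n\ge|\hat y|$, and put $\mathbf a=0^{n-|\hat y|}\hat y$. Using the space bound of $\mathcal M$, choose a power $N\ge n$ of 3 that bounds the code length of every configuration in the run on $y$.

By Lemma 1(c), Lemma 2 and Corollary 4, the machine $\mathcal M$ accepts $y$ if and only if
$$[\mathbf a]^{N/n}\,q_0\quad\text{is conjugate to}\quad x_0^N\,q_f.\tag{6}$$
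For type 3, $N$ is polynomial in $|y|$, so both words can be written down in polynomial time. For type 4, $\log N$ is polynomial in $|y|$, so repeated squaring gives SLPs for both words in polynomial time. ∎

## 6. The word problem

Let $y$ be an input of type 1 or 2, and let $T\ge1$ be the time bound of $\mathcal M$ on $y$. We build a horizontal word $u$, which serves as memory, and a vertical word $P$, which serves as a program. Each is compressible by itself. The rectangle they span carries out the computation.

### The computation as a recurrence

Put $n=|c(y)|$ and $S=n+T+5$. Define $d_0,d_1,\ldots\in\Sigma$ by
$$d_0\cdots d_S=00\,c(y)\,0^{S-n-1},\qquad d_{\ell+S+1}=\Phi(d_\ell,d_{\ell+1},d_{\ell+2})\quad(\ell\ge0).\tag{7}$$
This sequence lists the space-time diagram in rows of width $S$. Indeed, the first two and last two entries of every row are blank, so the ends of consecutive rows do not interfere.

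Let $L=2^{m-2}$ be the least power of two with $L\ge TS$. Then $L+S+1<2^m$. The prefix $d_0\cdots d_{L+S+1}$ contains rows $0,\dots,T$. It therefore contains exactly one accepting symbol if $\mathcal M$ accepts $y$, and none otherwise.

### Addresses

Put $N=9^m$ and $J=(N-1)/2=\sum_{j<m}4\cdot9^j$. For $0\le\ell<2^m$ with binary digits $\ell_j$, define
$$\mathrm{pos}(\ell)=\sum_{j<m}(1+2\ell_j)\,9^j.$$
This function is strictly increasing. If $\nu_2$ denotes the 2-adic valuation, then for $\ell\ge1$
$$\mathrm{pos}(\ell)-\mathrm{pos}(\ell-1)=\Delta(\nu_2(\ell)),\qquad\text{where }\Delta(j)=\frac{7\cdot9^j+1}{4}.\tag{8}$$

**Lemma 5.** For $0\le\ell,\ell'<2^m$, the coefficient of $z^{\mathrm{pos}(\ell')}$ in $E_{J-\mathrm{pos}(\ell)}$ is nonzero if and only if $\ell=\ell'$.

*Proof.* The $j$-th base-9 digits of $\mathrm{pos}(\ell')$ and $J-\mathrm{pos}(\ell)$ are $1+2\ell'_j$ and $3-2\ell_j$. In ternary, each of these is $01$ or $10$. They have a 1 in a common position exactly when they are equal, that is, when $\ell_j\ne\ell'_j$. Apply Lemma 1(d). ∎

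### Memory and program

Let $u$ be the following word of $N$ cells, numbered from 0.

- The active cells are those at the positions $\mathrm{pos}(\ell)$ with $0\le\ell<2^m$.
- For $\ell\le S$, the cell at $\mathrm{pos}(\ell)$ has datum $d_\ell$. All other data are $0$.
- Every cell has $\rho=(1,1,1,1)$.

In a word of $N$ cells, the coordinates $\rho_i$ form an element of $R_N$, which we call *track $i$*. We say that the track *points at $\ell$* if it equals $E_{J-\mathrm{pos}(\ell)}$. By Lemma 5, it is then nonzero in exactly one active cell, the one at $\mathrm{pos}(\ell)$.

Initially each track equals $E_{N-1}=E_{2J}$. By (R3) and (2), pushing $k_i(0)$ through the word multiplies track $i$ by $w$ and changes nothing else in the word. So, by Lemma 1(a), $J+\mathrm{pos}(\ell)$ such pushes make the track point at $\ell$. By (8), $\Delta(\nu_2(\ell))$ pushes move it from $\ell-1$ to $\ell$.

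Put $(o_1,o_2,o_3,o_4)=(0,1,2,S+1)$, and define
$$Z_0=g(0,0,0)\prod_{i=1}^4k_i(0)^{J+\mathrm{pos}(o_i)},$$
$$Z_\ell=g(0,0,0)\prod_{i=1}^4k_i(0)^{\Delta(\nu_2(\ell+o_i))}\qquad(1\le\ell\le L),$$
$$P=Z_L\cdots Z_1Z_0.$$

**Lemma 6.** The commutator of $e$ and $(Pu)^{-1}\,r(0)\,(Pu)$ is trivial in $\Gamma$ if and only if $\mathcal M$ rejects $y$.

*Proof.* Push $P$ through $u$. When the $g$-letter of $Z_\ell$ is pushed, track $i$ points at $\ell+o_i$. These four indices are distinct and increasing in $i$. So exactly four cells have a role, and they occur in the order of roles $1,2,3,4$.

By induction on $\ell$, their data are $d_\ell$, $d_{\ell+1}$, $d_{\ell+2}$ and $0$. By (R4), the $g$-letter collects the first three data and changes the fourth to
$$\Phi(d_\ell,d_{\ell+1},d_{\ell+2})=d_{\ell+S+1}.$$

Hence $Pu=u'P'$, where $P'$ consists of $k$-letters and $g$-letters. In $u'$, the cell at $\mathrm{pos}(\ell)$ has datum $d_\ell$ for $\ell\le L+S+1$, and all other data are $0$.

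By (R5), $r(0)u'=u'r(\theta)$, where $\theta=1$ if $\mathcal M$ accepts and $\theta=0$ otherwise. Therefore
$$(Pu)^{-1}\,r(0)\,(Pu)=P'^{-1}\,r(\theta)\,P'.$$
The letter $e$ commutes with $P'$ by (R7). By (R6) and Fact 1, it commutes with $r(\theta)$ if and only if $\theta=0$. ∎

**Lemma 7.** Given $y$, and $T$ in binary, SLPs for $u$ and $P$ can be computed in polynomial time.

*Proof.* *The word $u$.* Let $O_0$ and $U_0$ be the inactive and the active cell with datum $0$ and $\rho=(1,1,1,1)$. Use the rules
$$O_{j+1}\to O_j^9,\qquad U_{j+1}\to O_j\,U_j\,O_j\,U_j\,O_j^5.$$
The word derived from $U_m$ differs from $u$ in at most $n$ known positions. Each of these can be corrected by copying the $O(m)$ rules on the path to it in the derivation tree.

*The word $P$.* Each single word $Z_\ell$ has an SLP of size $O(m)$, by repeated squaring.

For a dyadic interval $I=\{b2^j+1,\dots,(b+1)2^j\}\subseteq\{1,\dots,L\}$, let $Z_I$ be the product of the $Z_\ell$ with $\ell\in I$, in decreasing order. Write $\ell=b2^j+a$ with $1\le a\le2^j$. If $2^j\nmid a+o_i$, then
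$$\nu_2(\ell+o_i)=\nu_2(a+o_i),$$
which does not depend on $b$. For each $i$ there is exactly one remaining value of $a$, and that value does not depend on $b$ either.

So $Z_I$ is determined by $j$ and by the four valuations $\nu_2(\ell+o_i)$ at these exceptional places. Call this quadruple the *signature* of $I$. It can be computed from $I$ in polynomial time, and there are at most $m^4$ signatures for each $j$.

Start with $I=\{1,\dots,L\}$ and work downwards in $j$, keeping one representative interval for each signature encountered. Split each representative into its lower half $I_0$ and upper half $I_1$. Add the rule $Z_I\to Z_{I_1}Z_{I_0}$, with each half replaced by its representative. This takes $O(m^5)$ rules and ends at single words $Z_\ell$. Finally, append $Z_0$. ∎

**Proof of statement 3.** For inputs of type 1, the numbers $T$, $L$ and $N$ are polynomial in $|y|$, and so is $|P|\le(L+1)(4N+1)$. The commutator in Lemma 6 can be written out using a fixed number of counters with $O(\log|y|)$ bits. This is a logspace reduction from the complement of $L_1$ to the word problem.

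For inputs of type 2, Lemma 7 yields an SLP for the commutator in polynomial time. This reduces the complement of $L_2$ to the compressed word problem.

Both P and EXPTIME are closed under complement, so the statement follows. ∎

## 7. Equations

We make the number $N$ in (6) an unknown. For this we must express by equations that $N$ is a power of 3.

Fix any transition $\tau_0$ and write $t_s=t(\tau_0,s,0)$. These letters satisfy (1).

**Lemma 8.** For odd integers $M$ and $N$, the two conditions
$$\text{(i)}\quad x_1^{-N}\,t_0^M\,x_1^N\in V,\qquad\qquad\text{(ii)}\quad t_1^M\,x_0^N\,t_1^{-M}\in H$$
hold together if and only if $M=N=3^j$ for some $j\ge0$.

*Proof.* Condition (i) says that $t_0^{|M|}$ fixes the coset $x_1^NV$ under left multiplication. Condition (ii) says that $x_0^{|N|}$ fixes the coset $Ht_1^M$ under right multiplication. By Fact 1, cosets of these two kinds correspond bijectively to reduced words over $A^{\pm1}$ and $B^{\pm1}$, respectively.

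Relation (1) gives
$$t_0\,x_a^{-1}=x_{-a}^{-1}\,t_{-a},\qquad t_s^{-1}\,x_0=x_s\,t_{-s}^{-1}.$$
If $N<0$, then pushing an odd number of letters $t_0$ through $x_1^N$ gives a negative word beginning with $x_2^{-1}$. So (i) fails. In the same way, (ii) fails if $M<0$, by looking at the last letter.

Now let $M,N>0$. The word $x_1^N$ corresponds to the unit $1/(1-z)$ of $R_N$. By (2), condition (i) is therefore equivalent to $w^M=1$ in $R_N$.

Write $M=3^jM'$ with $3\nmid M'$, so that $j=\nu_3(M)$. Then
$$w^M-1=(w^{M'}-1)^{3^j}=(2M'z+\cdots)^{3^j}$$
vanishes to order exactly $3^j$ at $z=0$. So (i) is equivalent to $N\le3^{\nu_3(M)}$.

Moving $x_0$ leftwards through $t_{s_{M-1}}\cdots t_{s_0}$ replaces $s_j$ by $s_j-\sum_{i<j}s_i$. This is again multiplication by $w$, now in $R_M$. So (ii) is equivalent to $M\le3^{\nu_3(N)}$.

Together, the two conditions say
$$N\le3^{\nu_3(M)}\le M\le3^{\nu_3(N)}\le N,$$
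which holds exactly when $M=N$ is a power of 3. ∎

**Proof of statement 4.** By (R7) and Fact 1, $H$ is the centralizer of $\{v_1,v_2\}$, and $V$ is the centralizer of $\{h_1,h_2\}$. So membership in $H$ and in $V$ can be expressed by equations.

Given $1\ne f\in H$, compute $k\ge1$ and an element $f_0\in H$ that is not a proper power, such that $f=f_0^k$. Then
$$\langle f\rangle=\{Y^k: Y\in H,\ Yf=fY\}.$$
So membership in a given cyclic subgroup of $H$ can be expressed using an auxiliary unknown. The same holds for $V$.

Let $y$ be an input of type 5, and define $n$ and $\mathbf a$ as in the proof of statement 2. Consider the following system in the unknowns $X,X_1,Y,Z,Z_1,G$:
$$X\in x_0\langle x_0^2\rangle,\qquad Z\in t_0\langle t_0^2\rangle,\qquad Y\in\langle[\mathbf a]\rangle,$$
$$X_1=t_2Xt_2^{-1},\qquad Z_1=x_1^{-1}Zx_1,$$
$$X_1^{-1}ZX_1\in V,\qquad Z_1XZ_1^{-1}\in H,$$
$$G\,Yq_0\,G^{-1}=Xq_f.$$

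The first line says that $X=x_0^N$ and $Z=t_0^M$ with $M$ and $N$ odd, and that $Y=[\mathbf a]^j$ for some integer $j$.

By (1), $t_2x_0t_2^{-1}=x_1$ and $x_1^{-1}t_0x_1=t_1$. So the second line says that $X_1=x_1^N$ and $Z_1=t_1^M$.

By Lemma 8, the third line says that $M=N$ is a power of 3.

There is a homomorphism $\Gamma\to\mathbb Z$ sending every letter of $A$ to $1$ and every letter of $B$ to $0$. Applying it to the last line gives $jn=N$.

The system is therefore solvable if and only if (6) holds for some power $N\ge n$ of 3. By Lemma 1(c), Lemma 2 and Corollary 4, this happens if and only if $\mathcal M$ accepts $y$. Since $L_5$ is undecidable, statement 4 follows. This completes the proof of the Theorem. ∎
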